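\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EQUI}{\textsf{EQUI}}
\newcommand{\NAP}{\textsf{NAP}}

\title{Non-clairvoyant Job Shops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a job shop, every job is a sequence of operations, and every operation needs a prescribed machine. We allow preemption and minimize the sum of completion times. The best published approximation ratio on $m$ machines is $O(\log m/\log\log m)$, and it has been open whether a constant ratio is possible.

We show that it is, and that no knowledge of the instance is needed. Every machine runs \EQUI, the policy that divides its capacity equally among the jobs present. Whenever the clock reaches a power of two, every job sleeps for a random time. This rule is $512$-competitive, although jobs arrive online and neither the lengths of their operations nor their future machines are known. Randomization is essential: the best deterministic ratio in this model is $\Theta(n)$ for $n$ jobs.

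The proof uses a product-form measure that is preserved as the jobs move through the shop. When the instance is known, the same measure gives a constant approximation for the weighted sum of completion times. This guarantee also holds without preemption if all operations have unit length.
\end{abstract}

\section{Introduction}

A packet crossing a network and a workpiece moving through a factory both need several resources in a fixed order. Often a resource learns of a request only when it arrives, and learns its length only when it ends. On a single machine this ignorance costs a factor of two in the average completion time, and equal sharing achieves that factor~\cite{MPT}. In a shop it looks far more harmful, because a delay on one machine changes which jobs meet on the next. Even with complete information, no constant approximation has been known. In this paper we obtain a constant factor from equal sharing and random delays alone. In using equal sharing we follow Cohen, D\"urr and Thang~\cite{CDT}, who study selfish jobs that each choose one machine. Under equal sharing two jobs harm each other by the same amount, so a single potential function records the cost of every job. They use this to show that selfish moves converge. In a job shop the moves are dictated by the routes, and we use a different potential to show that these moves cannot destroy the randomness of the initial delays.

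\subsection{Preliminaries}

\paragraph{Job shops}
There are $n$ jobs and $m$ machines. Job $j$ has an integer release date $r_j\ge0$ and a nonempty sequence of \emph{operations}, each with a machine and a positive integer length. An operation becomes available when its predecessor is complete, and the first one becomes available at time $r_j$. A job may visit a machine many times. The shop is \emph{acyclic} if no job does so, and it is a \emph{flow shop} if every job visits the machines $1,\ldots,m$ in this order. We write $q_{ij}$ for the total length of the operations of job $j$ on machine $i$. The \emph{length} of job $j$ is $D_j=\sum_i q_{ij}$, and the \emph{load} of a set $S$ of jobs on machine $i$ is $\sum_{j\in S}q_{ij}$.

\paragraph{Schedules}
At any time a machine gives its available operations rates that sum to at most $1$. The completion time $C_j$ is the time at which the last operation of job $j$ ends. Our schedules have piecewise constant rates, and no job changes operation within a piece. Once such a schedule is computed, the shares within each piece can be executed one after another. This gives an ordinary preemptive schedule in which no job completes later.

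\paragraph{Information}
A \emph{non-clairvoyant} algorithm sees the released jobs, the machine of each available operation, and everything that has happened so far. It does not see the length of an unfinished operation, nor the number, machines or lengths of later operations. It is \emph{$c$-competitive} if, on every instance fixed in advance, its expected value of $\sum_j C_j$ is at most $c$ times the optimum.

\paragraph{Target vectors}
We call $(B_1,\ldots,B_n)$ a \emph{target vector} if
\begin{equation}\label{eq:target}
 B_j\ge r_j+D_j \quad\text{for all } j,
 \qquad\text{and}\qquad
 \sum_{j:\,B_j\le L}q_{ij}\le L \quad\text{for all } i \text{ and all } L\ge0 .
\end{equation}
The completion times of any schedule form a target vector. Our competitive analysis uses no other property of the optimum.

\paragraph{Policies}
Under \EQUI, a machine with $k$ jobs present runs each of them at rate $1/k$. The algorithm \NAP\ divides time into \emph{rounds} $[2^k,2^{k+1})$, for $k=0,1,2,\ldots$ The jobs taking part in round $k$ are those that are released and unfinished at time $2^k$. Each of them sleeps for an independent, uniformly random time in $(0,2^k]$, and then resumes where it had stopped. Every machine applies \EQUI\ to the jobs that are awake. Apart from the clock, no coordination between machines or jobs is needed.

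\paragraph{Example}
Take a flow shop with $n$ jobs released at time $0$, $n$ machines and unit operations. Under plain \EQUI\ the jobs travel as a convoy, and all complete at time $n^2$. A pipeline completes them by time $2n-1$. Random delays break up this convoy. The difficulty is that the positions of the jobs become dependent after the first collisions, so new convoys might form.

\subsection{Previous and related work}

Most work on job shops concerns the makespan. It is compared with $lb$, the larger of the maximum load and the maximum job length. Leighton, Maggs and Rao~\cite{LMR} proved that acyclic shops with unit operations have schedules of length $O(lb)$. For that case, Ostrovsky and Rabani~\cite{OR} gave a local protocol with an additive polylogarithmic loss. Shmoys, Stein and Wein~\cite{SSW} obtained a polylogarithmic ratio for general shops. Random initial delays come from this line of work. With preemption, Feige and Scheideler~\cite{FS} proved the bound $O(lb\log\log lb)$ for acyclic shops, and Bansal, Kimbrel and Sviridenko~\cite{BKS} obtained the ratio $O(\log m/\log\log m)$ for general shops.

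Queyranne and Sviridenko~\cite{QS} showed that makespan guarantees relative to $lb$ carry over to $\sum_j w_jC_j$, up to a constant factor. Together with~\cite{BKS}, this gives the best published ratio that we know for general preemptive shops, with or without weights. Without preemption a constant ratio is ruled out, for both the makespan and the sum of completion times, under a standard complexity assumption; this is due to Mastrolilli and Svensson~\cite{MS}.

The non-clairvoyant model was introduced by Motwani, Phillips and Torng~\cite{MPT}, whose lower bound of $2$ also applies to randomized algorithms. Constant ratios are known under general packing constraints~\cite{IKM} and for precedence constraints on identical machines~\cite{GGKS,JW}. J\"ager, Lindermayr and Zondervan~\cite{JLZ} recently proved the optimal ratio $2$ for unrelated machines without release dates. These results do not cover job shops, where the machine that a job needs changes as it progresses. Kimbrel and Saia~\cite{KS} studied online preemptive job shops with two machines, for the makespan.

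In queueing theory \EQUI\ is called processor sharing, and networks of such queues have a product-form stationary distribution~\cite{BCMP,Kelly}. Identity~\eqref{eq:potential} below is the balance property behind that fact~\cite{Whittle}. Lemma~\ref{lem:flow} is a deterministic form of it, and the distribution sampled in Lemma~\ref{lem:copies} is the classical stationary one. Processor sharing has been used to bound packet delays under Poisson arrivals~\cite{HW}, and entropy arguments have been used to prove stability of related networks~\cite{Bramson}. Our main theorem concerns a finite worst-case instance, which is not in a stationary state and whose machines may be arbitrarily overloaded.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline
setting & earlier & this paper\\ \hline
non-clairvoyant, randomized, $\sum C_j$ & at least $2$ \cite{MPT} & at most $512$\\ \hline
non-clairvoyant, deterministic, $\sum C_j$ & at least $2$ \cite{MPT} & $\Theta(n)$\\ \hline
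offline, preemptive, $\sum w_jC_j$ & $O(\frac{\log m}{\log\log m})$ \cite{BKS,QS} & at most $320$\\ \hline
offline, unit operations, $\sum w_jC_j$ & $O(\frac{\log m}{\log\log m})$ \cite{BKS,QS} & at most $320$\\ \hline
\end{tabular}
\caption{Ratios for general job shops. The last row is without preemption. Our offline algorithms are randomized.}
\label{table:ratios}
\end{table}

\subsection{Our contribution}

We settle the constant-factor approximability of preemptive job shops for the sum of completion times, with weights and release dates. For the unweighted sum we achieve a constant even non-clairvoyantly; see Table~\ref{table:ratios}. We have not optimized the constants.

In Section~\ref{sec:measure} we show that a potential for \EQUI\ defines an invariant measure. From it we derive a moment inequality for the positions of the jobs at the end of a round.

In Section~\ref{sec:inefficiency} we use this inequality to analyze \NAP. A non-clairvoyant algorithm cannot select jobs whose loads fit into a round, so the analysis must tolerate overloaded machines. We handle them by weighting each point of a job with the probability that the algorithm reaches it. With these weights no machine is overloaded, whatever the instance. We then prove the deterministic lower bound and the offline results.

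\section{Existence of an invariant measure}\label{sec:measure}

In this section we fix a set of jobs, ignore release dates, and allow operations of arbitrary positive real length.

\medskip\noindent
\textbf{Summary of results on the motion of the jobs:}
{\it Suppose that every machine runs \EQUI.
\begin{enumerate}
\item The motion preserves volume, when a state with $n_i$ jobs on machine $i$ has weight $\prod_i n_i!$.
\item After uniformly random delays, the positions satisfy a moment bound that depends only on weighted machine loads.
\item If the jobs are known, each one can be completed with probability at least $3/4$ in time $O(lb)$.
\end{enumerate}}

\subsection{The \EQUI\ policy and its potential}

The \emph{position} $x_j$ of job $j$ is the amount of processing that it has received. We extend positions to the whole real line. A job that will sleep for $u$ more time units has position $-u$, and a completed job continues beyond $D_j$ at speed $1$. The operations divide $[0,D_j)$ into intervals of the form $[a,b)$. Let $A_{ij}$ be the union of those that belong to machine $i$.

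For a state $x\in\R^n$, define
\[
 n_i(x)=|\{j: x_j\in A_{ij}\}|
 \qquad\text{and}\qquad
 \Psi(x)=\prod_{i=1}^m n_i(x)!\,.
\]
The speed $v_j(x)$ of job $j$ is $1/n_i(x)$ if $x_j\in A_{ij}$, and is $1$ if $x_j\notin[0,D_j)$. Let $\Psi_{-j}(x)$ be the value of $\Psi$ when job $j$ is removed. Then
\begin{equation}\label{eq:potential}
 \Psi(x)\,v_j(x)=\Psi_{-j}(x),\qquad\text{which does not depend on } x_j .
\end{equation}
Thus $\ln\Psi$ is an exact potential for the costs $\ln(1/v_j)$, namely Rosenthal's potential~\cite{Rosenthal}. This is an instantaneous version of the property proved in~\cite{CDT}, that removing a job lowers the potential by exactly the cost of that job.

A \emph{wall} is a hyperplane $\{x_j=b\}$, where $b$ is an endpoint of an operation of job $j$. The walls cut $\R^n$ into finitely many half-open boxes, on each of which $v$ and $\Psi$ are constant. All speeds are positive, so every state has a well-defined piecewise linear trajectory. Let $\phi_t(x)$ be the state reached from $x$ after time $t$. We state the invariance in the direction that we need.

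\begin{lemma}\label{lem:flow}
For every $t\ge0$ and every measurable $F:\R^n\to[0,\infty)$,
\[
 \int F(\phi_t(x))\,\Psi(x)\,dx\;\le\;\int F(y)\,\Psi(y)\,dy .
\]
\end{lemma}

\begin{proof}
First, $\phi_t$ is injective. Suppose that two trajectories meet for the first time at a positive time, in a point $y$. Just before, both lie in the box that contains $y-(\varepsilon,\ldots,\varepsilon)$ for all small $\varepsilon>0$. They have the same velocity there, so they had already met, a contradiction.

Next, fix a sequence of boxes in which consecutive boxes are separated by a single wall, and consider trajectories that follow it. Inside a box with velocity $v$, the state at time $s$ has the form $z+sv$. In the first box, $z$ is the starting point $x$. Suppose that the trajectory leaves through the wall $\{x_j=b\}$ and enters a box with velocity $v'$. It does so at time $(b-z_j)/v_j$, so $z$ is replaced by
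\[
 z'=z+\frac{b-z_j}{v_j}\,(v-v').
\]
The map $z\mapsto z'$ is affine, with linear part $I-(v-v')e_j^{\top}/v_j$. Its determinant is
\[
 1-\frac{v_j-v'_j}{v_j}=\frac{v'_j}{v_j}=\frac{\Psi}{\Psi'},
\]
where $\Psi$ and $\Psi'$ are the values on the two boxes. The last equality follows from~\eqref{eq:potential}, since the boxes differ only in coordinate $j$. These ratios telescope. Hence, in every box of the sequence, $z$ is an invertible affine function of $x$, whose determinant is $\Psi(x)$ divided by the value of $\Psi$ on that box.

Call $x$ \emph{irregular} if its trajectory during $[0,t]$ starts on a wall, ends on a wall, or meets two walls at once. Consider the first such event, and the box occupied just before it (the initial box if the event is at time $0$). The event forces the corresponding $z$ into a hyperplane determined by that box and the walls involved. Since $z$ is an invertible affine function of $x$, the irregular points lie in finitely many hyperplanes and can be ignored.

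The remaining points fall into finitely many polyhedral classes, according to their sequence of boxes. On each class $\phi_t$ is affine, with determinant $\Psi(x)/\Psi(\phi_t(x))$. Substitute $y=\phi_t(x)$ on each class and add the results. The images are disjoint by injectivity, which gives the inequality.
\end{proof}

\subsection{The \EQUI\ policy after random delays}

In a round of length $T$, the initial state is uniform in $[-T,0)^n$. Let $X=(X_1,\ldots,X_n)$ be the state at the end of the round. Then $0\le X_j\le T$, and job $j$ is unfinished exactly when $X_j<D_j$.

\begin{lemma}\label{lem:moment}
For each job $j$, let $g_j:[0,\infty)\to[0,\infty)$ be a measurable function that equals $1$ on $[D_j,\infty)$. Put
\[
 a_{ij}=\frac1T\int_{A_{ij}}g_j(x)\,dx
 \qquad\text{and}\qquad
 \rho_i=\sum_j a_{ij}.
\]
If $\rho_i<1$ for all $i$, then
\[
 \E\prod_j g_j(X_j)\;\le\;\prod_i\frac1{1-\rho_i}.
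\]
\end{lemma}

\begin{proof}
Initially all jobs sleep, so $\Psi=1$ on $[-T,0)^n$. Apply Lemma~\ref{lem:flow} to the function that equals $\prod_j g_j(y_j)$ on $[0,T]^n$ and vanishes elsewhere. This gives
\[
 \E\prod_j g_j(X_j)\le\frac1{T^n}\int_{[0,T]^n}\Psi(y)\prod_j g_j(y_j)\,dy .
\]
Split the integral according to the sets $S_i=\{j:y_j\in A_{ij}\}$. On each part $\Psi=\prod_i|S_i|!$, and the integral factors over the jobs. Including the normalization by $T$, a job in $S_i$ contributes at most $a_{ij}$, and a job in none of the sets contributes at most $1$. If we drop the requirement that the sets are disjoint, we obtain the upper bound
\[
 \prod_i\ \sum_{S}|S|!\prod_{j\in S}a_{ij}\;\le\;\prod_i\sum_{k\ge0}\rho_i^k .
\]
The last step holds because the product over a set of size $k$ occurs $k!$ times in the expansion of $\rho_i^k$.
\end{proof}

\subsection{The \EQUI\ policy with fictitious copies}

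Lemma~\ref{lem:moment} will control the number of unfinished jobs. When the routes are known, we can simulate a stationary network and obtain a guarantee for each job separately.

\begin{lemma}\label{lem:copies}
Suppose that all job lengths and all machine loads are at most $L$. One can sample a schedule of length $20L$ in which every job is either completed or left untouched, and each job is completed with probability at least $3/4$.
\end{lemma}

\begin{proof}
Let $T=20L$, $\lambda=1/(10L)$ and $\rho_i=\lambda\sum_j q_{ij}\le1/10$. We simulate \EQUI\ on a random collection of copies of the jobs.

For $t\in\{0,T\}$, let $P_t$ be the distribution in which the copies of job $j$ form a Poisson process of intensity $\lambda$ on $[t-T,D_j+t)$, independently for all $j$. Under $P_t$, the numbers $n_i$ are independent Poisson variables with means $\rho_i$. For both values of $t$, the mean of $\Psi$ is therefore $Z=\prod_i e^{-\rho_i}/(1-\rho_i)$. Let $Q_t$ have density $\Psi/Z$ with respect to $P_t$.

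This reweighting changes only the distribution of the numbers $n_i$. Under $Q_t$ they are independent, and $n_i=k$ with probability $(1-\rho_i)\rho_i^k$. The copies on machine $i$ are placed independently and uniformly on the disjoint union of the sets $A_{ij}$. The copies outside the machines still form Poisson processes. In particular, $Q_0$ is easy to sample.

Draw a state from $Q_0$ and run \EQUI\ for time $T$. Every copy of job $j$ moves from $[-T,D_j)$ into $[0,D_j+T)$. On the states with $k_j$ copies of each job $j$, both $Q_0$ and $Q_T$ have the density
\[
 \frac{\Psi(x)}{Z}\prod_j e^{-\lambda(D_j+T)}\frac{\lambda^{k_j}}{k_j!}
\]
on their respective domains. By Lemma~\ref{lem:flow}, the expectation of a nonnegative function of the final state is thus at most its expectation under $Q_T$. So the expected number of copies of job $j$ that are on a machine at time $T$ is at most
\[
 \sum_i\frac{\lambda q_{ij}}{1-\rho_i}\le\frac{10}{9}\lambda D_j\le\frac19 .
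\]
The probability that no copy of job $j$ starts in $[-T,0)$ is $e^{-\lambda T}=e^{-2}$. Hence, with probability at least $1-1/9-e^{-2}>3/4$, some copy of job $j$ traverses all of $[0,D_j)$. In that case, give the real job the processing of one such copy. Leave the shares of all other copies idle.
\end{proof}

\section{Inefficiency of schedules under the \EQUI\ policy}\label{sec:inefficiency}

\noindent
\textbf{Summary of results on completion times:}
{\it The following statements hold for job shops with release dates.
\begin{enumerate}
\item \NAP\ is $512$-competitive for $\sum_j C_j$. For every fixed $p$, it also has a constant ratio for the $\ell_p$ norm of the completion times.
\item The best deterministic non-clairvoyant ratio for $\sum_j C_j$ is $\Theta(n)$.
\item There is a randomized $320$-approximation for $\sum_j w_jC_j$. It needs no preemption if all operations have unit length.
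\end{enumerate}}

\subsection{Randomized non-clairvoyant scheduling}

We first study one round. The set $G$ in the next lemma is used only in the analysis, and nothing is assumed about the jobs outside it.

\begin{lemma}\label{lem:round}
Consider a round of length $T$ with $n$ jobs, and let $L\le T/16$. Let $G$ be a set of these jobs, each of remaining length at most $L$, whose remaining load on every machine is at most $L$. Put $b=n-|G|$. The expected number of jobs that are unfinished after the round is at most
\[
 \frac{4L}{T}\,n+4b .
\]
\end{lemma}

\begin{proof}
We use the notation of Section~\ref{sec:measure} for the remaining parts of the jobs. Let
\[
 h_j(x)=\Pr[X_j\ge x]
\]
be the probability that job $j$ reaches position $x$. Then $\int_{A_{ij}}h_j$ is the expected amount of work that machine $i$ performs on job $j$. In one round a machine performs at most $T$ units of work, and a job receives at most $T$ units. Therefore
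\begin{equation}\label{eq:work}
 \sum_j\int_{A_{ij}}h_j\le T\quad\text{for all } i,
 \qquad
 \sum_i\int_{A_{ij}}h_j\le T\quad\text{for all } j .
\end{equation}
Since $h_j$ is the tail function of $X_j$, we also have $\Pr[h_j(X_j)\le s]\le s$ for all $s\in[0,1]$. It follows that
\begin{equation}\label{eq:tail}
 \E[-\ln h_j(X_j)]\le\int_0^\infty e^{-u}\,du=1 .
\end{equation}

For $0\le x<D_j$ define
\[
 g_j(x)=\begin{cases} e & \text{if } j\in G,\\ h_j(x)/4 & \text{if } j\notin G,\end{cases}
\]
and let $g_j(x)=1$ for $x\ge D_j$. By the assumptions on $G$ and by~\eqref{eq:work}, the numbers $\rho_i$ of Lemma~\ref{lem:moment} satisfy
\[
 \rho_i\le\frac{eL}{T}+\frac14<\frac12
 \qquad\text{and}\qquad
 \sum_i\rho_i\le\frac{eL}{T}\,n+\frac b4 .
\]
For $0\le\rho\le1/2$, convexity gives $-\ln(1-\rho)\le(2\ln2)\rho\le1.4\rho$. By Jensen's inequality and Lemma~\ref{lem:moment},
\begin{equation}\label{eq:jensen}
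 \sum_j\E\ln g_j(X_j)\;\le\;\ln\E\prod_j g_j(X_j)\;\le\;1.4\left(\frac{eL}{T}\,n+\frac b4\right).
\end{equation}

Let $U$ be the number of jobs of $G$ that remain unfinished. For $j\in G$, the value $\ln g_j(X_j)$ is $1$ if job $j$ is unfinished, and $0$ otherwise. For $j\notin G$ we have $g_j\ge h_j/4$ everywhere, so $\E\ln g_j(X_j)\ge-1-\ln4$ by~\eqref{eq:tail}. The left side of~\eqref{eq:jensen} is thus at least $\E U-(1+\ln4)b$, and
\[
 \E U\le\frac{1.4\,eL}{T}\,n+(1.35+\ln4)\,b\le\frac{4L}{T}\,n+3b .
\]
At most $b$ further jobs are unfinished.
\end{proof}

\begin{theorem}\label{thm:main}
For every target vector $B$ and every real $p\ge1$, the completion times of \NAP\ satisfy
\[
 \Big(\E\sum_j C_j^p\Big)^{1/p}\le 2^{p+8}\Big(\sum_j B_j^p\Big)^{1/p}.
\]
In particular, \NAP\ is $512$-competitive for the sum of completion times.
\end{theorem}

\begin{proof}
Put $K=2^{p+3}\ge16$. Let $N_k$ be the number of jobs with $C_j>2^k$, and let $M_k$ be the number of jobs with $B_j>2^k/K$.

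Condition on the history up to time $2^k$. Apply Lemma~\ref{lem:round} with $T=2^k$ and $L=2^k/K$, taking for $G$ the participating jobs with $B_j\le L$. Its assumptions follow from~\eqref{eq:target}. The participating jobs outside $G$ are counted in $M_k$. So are the jobs not yet released, since they have $B_j\ge r_j>2^k$. Hence
\[
 \E N_{k+1}\le\frac4K\,\E N_k+4M_k .
\]
Multiplication by $2^{(k+1)p}$ gives
\[
 2^{(k+1)p}\,\E N_{k+1}\le\frac12\,2^{kp}\,\E N_k+\frac K2\,2^{kp}M_k .
\]
We sum over a finite initial range of $k$, use $N_0\le n$, rearrange, and let the range grow. This yields
\begin{equation}\label{eq:sum}
 \sum_{k\ge0}2^{kp}\,\E N_k\le 2n+K\sum_{k\ge0}2^{kp}M_k .
\end{equation}

For every $y\ge1$, summing a geometric series shows that
\[
 y^p-1\;\le\;(2^p-1)\sum_{k\ge0:\ 2^k<y}2^{kp}\;\le\;(2y)^p-1 .
\]
Use the first inequality with $y=C_j$ and the second with $y=KB_j$; both numbers are at least $D_j\ge1$. Together with~\eqref{eq:sum} we get
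\[
 \E\sum_j C_j^p\le n+2(2^p-1)n+K\sum_j\big((2KB_j)^p-1\big)\le K(2K)^p\sum_j B_j^p .
\]
Finally, $K(2K)^p=2^{p^2+5p+3}\le2^{p(p+8)}$. For the last claim, take $p=1$ and let $B$ be the vector of optimal completion times.
\end{proof}

If every machine has load at most $\Lambda$, then $B_j=r_j+D_j+\Lambda$ is a target vector. So \NAP\ satisfies
\begin{equation}\label{eq:load}
 \E\sum_j C_j\le512\sum_j(r_j+D_j+\Lambda).
\end{equation}
In routing terms, the average delivery time is of the order of congestion plus average path length, for arbitrary transmission times and for paths that may repeat edges.

\subsection{Deterministic non-clairvoyant scheduling}

Against a deterministic algorithm, an adversary can keep all useful work on one machine at a time.

\begin{theorem}
Plain \EQUI\ is $n$-competitive. Every deterministic non-clairvoyant algorithm has ratio at least $n/2048$, already on flow shops with $n$ machines and no release dates.
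\end{theorem}

\begin{proof}
\emph{(Upper bound)}\quad Under \EQUI\ every released, unfinished job runs at rate at least $1/n$. Hence $C_j\le r_j+nD_j$, while every schedule has $C_j\ge r_j+D_j$.

\emph{(Lower bound)}\quad We construct the instance while simulating the algorithm. For $i=1,\ldots,n$, let no operation on machine $i$ complete up to time $in$. At that time, if job $j$ has received $e_{ij}$ units of processing on machine $i$, fix the length of this operation to be $\lfloor e_{ij}\rfloor+1$. This exceeds $e_{ij}$, so it agrees with everything that the algorithm has observed. On the resulting instance the algorithm behaves as in the simulation. Every job completes after time $n^2$, for a total of at least $n^3$.

No operation on machine $i$ is available before time $(i-1)n$. Thus $\sum_j e_{ij}\le n$, every machine has load at most $2n$, and $\sum_j D_j\le2n^2$. By~\eqref{eq:load}, the optimum is at most $512\cdot4n^2$.
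\end{proof}

\subsection{Weighted completion times}

Now the instance is known, and job $j$ has a weight $w_j\ge0$. We combine Lemma~\ref{lem:copies} with the standard use of a linear relaxation and doubling intervals~\cite{HSSW,QS}.

\begin{theorem}\label{thm:weighted}
There is a randomized algorithm, with expected polynomial running time, that finds a preemptive schedule whose expected value of $\sum_j w_jC_j$ is at most $320$ times the optimum.
\end{theorem}

\begin{proof}
Minimize $\sum_j w_jz_j$ subject to $z_j\ge r_j+D_j$ for all $j$, and
\[
 \sum_{j\in S}q_{ij}z_j\ge\frac12\Big(\sum_{j\in S}q_{ij}\Big)^2+\frac12\sum_{j\in S}q_{ij}^2
 \qquad\text{for all machines $i$ and job sets $S$.}
\]
The completion times of any schedule are feasible for this program. Indeed, if $S$ is ordered by completion time, each $C_j$ is at least the load of the prefix that ends with $j$. Queyranne~\cite{Queyranne} showed that these inequalities can be separated in polynomial time, so we can compute an optimal solution $z$.

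The vector $B=2z$ is a target vector. To see this, let $q$ be the load of $S=\{j:B_j\le L\}$ on some machine. The constraint for $S$ gives $qL/2\ge q^2/2$, so $q\le L$.

In the round $[2^k,2^{k+1})$, apply Lemma~\ref{lem:copies} with $L=2^k/20$ to the unfinished jobs with $B_j\le L$. All of them are released. Job $j$ first takes part in a round $k_0$ with $2^{k_0}<40B_j$. In each round from then on, it is completed with conditional probability at least $3/4$. Hence
\[
 \E C_j\le\sum_{s\ge0}4^{-s}\,2^{k_0+s+1}=4\cdot2^{k_0}\le320\,z_j .
\]

It remains to consider the running time. The number of rounds and the number of copies per round have polynomial means and exponential tails. The simulation has one event for each endpoint of an operation of a copy. Every comparison tests the sign of an affine function of the random positions, with rational coefficients of size polynomial in the input and the number of events. So we may reveal bits of these positions until all comparisons are decided, and then use rational positions with those bits. There are at most exponentially many possible tests, so polynomially many bits suffice in expectation. The round in which each job completes is unchanged, and our bound uses only that round.
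\end{proof}

\subsection{Unit operations}

For unit operations, Theorem~\ref{thm:weighted} extends to non-preemptive schedules by a standard matching argument.

\begin{proposition}
If all operations have unit length, a preemptive schedule can be converted in polynomial time into a non-preemptive one in which no job completes later.
\end{proposition}

\begin{proof}
To an operation that starts at time $a$ and completes at time $b\ge a+1$, assign the window $[\lfloor a\rfloor,\lfloor b\rfloor)$. The windows of a job are disjoint, appear in the correct order, and respect its release date. Fix a machine and integers $u<v$. The operations of this machine whose windows lie in $[u,v)$ started no earlier than $u$ and completed strictly before $v+1$. So there are at most $v-u$ of them. This is Hall's condition for matching the operations to distinct unit slots within their windows, and any such matching gives the required schedule.
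\end{proof}

\section{Conclusion and open questions}

We have shown that preemptive job shops admit a constant approximation for the weighted sum of completion times. Without weights, a constant is achieved by machines that share their time equally and know nothing about the jobs. The reason is the balance property of \EQUI: it fixes exactly how much the motion can concentrate a random initial state.

Our non-clairvoyant bound counts unfinished jobs and does not protect any particular job. Is there a non-clairvoyant algorithm with a constant ratio for arbitrary weights? For equal weights, the best randomized ratio lies between $2$ and $512$, and it would be interesting to know whether it exceeds the single-machine value. Finally, our bounds do not give a constant ratio for the makespan, which requires all jobs to succeed simultaneously.

\end{document}
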